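\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\cris}{\mathrm{cris}}
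\newcommand{\rig}{\mathrm{rig}}
\newcommand{\ps}{\mathrm{ps}}
\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{The dimension of big parabolic eigenvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Loeffler has conjectured that the automorphic forms which are nearly ordinary for a parabolic subgroup $P$ vary in $p$-adic families whose dimension is that of a Borel subgroup of the Levi factor of $P$.
We prove this for definite unitary groups of any rank, any $P$ and any split prime $p$, on every component whose Galois representation is generically irreducible over the cyclotomic tower.
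We prove the same formula for families of finite slope, and show that these families fill out irreducible components of the corresponding spaces of Galois representations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$.
The number of parameters in which an automorphic form can be deformed $p$-adically depends on the condition imposed at $p$.
Two cases are classical, at least for a group with discrete series.
Forms that are nearly ordinary or of finite slope for a Borel subgroup move in Hida families and eigenvarieties, which have the dimension of a maximal torus.
Forms subject to no condition are parametrised by the big Hecke algebra, whose generic fibre is expected to have the dimension of a Borel subgroup.

Between these extremes there is one condition for each parabolic subgroup $P$.
Loeffler \cite{Lo2} calls the resulting spaces \emph{big parabolic eigenvarieties}, and proposes them as the natural domains of $p$-adic $L$-functions and Euler systems.
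He conjectures that the big $P$-nearly ordinary eigenvariety is the formal spectrum of a Hecke algebra, and that its relative dimension is $\dim B_M$, where $B_M$ is a Borel subgroup of the Levi factor $M$ of $P$.
The purpose of this article is to prove this formula for definite unitary groups under an irreducibility hypothesis, together with its analogue in finite slope.

\subsection{Nearly ordinary Hecke algebras}

Let $F$ be a CM field that is unramified at all finite places over its maximal totally real subfield $F^+$, and let $G$ be the definite unitary group over $F^+$ of the standard hermitian form in $n$ variables.
We assume that each place $v \mid p$ of $F^+$ splits in $F$, so that $G(F^+ \otimes_\Q \Q_p) \simeq \prod_{v \mid p} \GL_n(F^+_v)$.
The prime $p$ may be $2$, and it may ramify in $F^+$.
Let $P = MN$ be a standard parabolic subgroup of this product, with blocks of sizes $n_{v,1}, \dots, n_{v,r_v}$ at $v$, and put
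\[
  d_P = \dim_{\Q_p} B_M = \sum_{v \mid p} [F^+_v : \Q_p] \sum_{k=1}^{r_v} \frac{n_{v,k}(n_{v,k}+1)}{2}.
\]
Fix a tame level as in Section~\ref{ss:setting}.
Let $\TT_P$ be the completed Hecke algebra acting on the $P$-nearly ordinary $p$-adic automorphic forms of this tame level (see Section~\ref{ss:hecke}).
No weight or type is fixed on $M$.
For every open maximal ideal $\m$, the ring $\TT_{P,\m}$ is Noetherian and carries an $n$-dimensional pseudorepresentation of $\Gal(\overline F / F)$.

\begin{theorem}\label{thm:ord}
Let $C$ be an irreducible component of $\Spec \TT_{P,\m}$.
Assume that $C$ has a $\Qpbar$-point whose Galois representation is irreducible on $\Gal(\overline F / F(\zeta_{p^\infty}))$.
Then $C$ has Krull dimension $1 + d_P$.
\end{theorem}

We also show that $C$ gives an irreducible component of the space of all conjugate self-dual $P$-nearly ordinary Galois representations; see Theorem~\ref{thm:ordprecise}.
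For non-Eisenstein ideals the hypothesis can usually be dropped.

\begin{corollary}\label{cor:ord}
Assume that $F^+_v / \Q_p$ is unramified for at least one $v \mid p$, and that the residual representation attached to $\m$ is absolutely irreducible.
Then $\TT_{P,\m}$ is equidimensional of Krull dimension $1 + d_P$.
\end{corollary}

There is no adequacy hypothesis here, and no condition on the residual representation at $p$.
Our argument does not apply to components, such as the endoscopic ones, on which the Galois representation is everywhere reducible over $F(\zeta_{p^\infty})$, and we prove nothing about them.

\subsection{Families of finite slope}

Let $\fX$ be the rigid space of conjugate self-dual $n$-dimensional Galois representations that are unramified away from $p$ and the tame level and are irreducible over $F(\zeta_{p^\infty})$.
Let $\widehat Z$ be the space of characters of the centre $Z$ of $M$.
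A classical eigenform of Iwahori level at $p$, with Galois representation in $\fX$, gives a point of $\fX \times \widehat Z$.
Its second coordinate records only the eigenvalues of the Hecke operators at $p$ that come from $Z$.
We define the \emph{big automorphic eigenvariety} $\cE_P$ to be the Zariski closure of these points.

On the Galois side, a point of $\widehat Z$ determines a character $\Delta_{v,j}$ of $(F^+_v)^\times$ for each $v \mid p$ and each partial sum $j = n_{v,1} + \dots + n_{v,k}$.
The \emph{big Galois eigenvariety} $\cX_P \subseteq \fX \times \widehat Z$ is cut out by asking that the $j$-th exterior power of the Galois representation have a period of type $\Delta_{v,j}$ at $v$ (Definition~\ref{def:XP}).
It contains all the points whose $(\varphi,\Gamma)$-modules have a filtration of type $P$ with determinants $\Delta_{v,j}$.

\begin{theorem}\label{thm:fs}
The space $\cE_P$ is equidimensional of dimension $d_P$, and it is a union of irreducible components of $\cX_P$.
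At the image of a regular non-critical classical point (Definition~\ref{def:good}), the two spaces are smooth and coincide locally, and the images of classical points accumulate.
\end{theorem}

\subsection{Relation to previous work}

When $P$ is a Borel subgroup, the dimension formulas belong to Hida theory \cite{Ge} and to the theory of eigenvarieties \cite{Ch1,Em1}.
For general $P$, one can fix a weight and a type on $M$ and vary them only by twisting.
This gives the \emph{small} parabolic eigenvarieties of \cite{Lo1,BW,BD2}.
In our setting these have dimension $\dim Z$, which decreases as $P$ grows.

When $P$ is the whole group, the lower bound for the dimension is the infinite fern.
It is due to Gouv\^ea--Mazur \cite{GM} for modular forms, to Chenevier \cite{Ch2} for unitary groups in three variables, to Hellmann--Margerin--Schraen \cite{HMS} in all ranks under Taylor--Wiles hypotheses, and to Hernandez--Schraen \cite{HS} without these hypotheses, for $p$ unramified.
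The last two papers deal with critical refinements by means of the local model of the trianguline variety \cite{BHS2}.
For this $P$, our argument is a new proof of the fern that does not use the local model.

For intermediate $P$, big $P$-ordinary Hecke algebras were studied by Breuil--Ding \cite{BD1} and Ding \cite{Di}.
The closest result to ours that we know of is in \cite{Di}, where their dimension is bounded below when $M$ is a product of copies of $\GL_1(\Q_p)$ and $\GL_2(\Q_p)$.
We allow blocks of any size over any $p$-adic field, and any finite slope.

Several of our tools come from these and related works.
Controlling tangent spaces by interpolating crystalline periods is an idea of Kisin \cite{Ki}, applied to exterior powers by Bella\"iche--Chenevier \cite{BC}.
Adding up the tangent spaces of several families through one Galois representation is Chenevier's strategy, and the proof of his local transversality theorem in \cite{Ch2} already passes through deformations that preserve a partial filtration.
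As in \cite{HS}, the passage from global to local deformations rests on the vanishing of adjoint Selmer groups proved by Newton--Thorne \cite{NT2}, which we use in the stronger form due to Thorne \cite{Th}.

\subsection{Methods}

We prove Theorem~\ref{thm:fs} for all $P$ at once, by induction from the Borel subgroup upwards.
Let $\rho$ be the Galois representation of a suitable classical point $x$.
By Thorne's theorem, the dual exponential map embeds the tangent space $T_\rho \fX$ in the Borel subalgebra $\fb$ that preserves the Hodge filtration.
The tangent space of $\cX_P$ lands in a subspace of dimension $d_P$, which gives the upper bound.

For the lower bound, let $P' \subset P$ be obtained by cutting a block of size $m$ into blocks of sizes $1$ and $m-1$.
Let $x'$ be the classical point obtained from $x$ by exchanging the first two Frobenius eigenvalues of that block.
The points $x$ and $x'$ have different images in $\cE_{P'}$ but the same image in $\cE_P$.
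By induction, they contribute two subspaces of $\fb$ of dimension at least $d_{P'}$.
A short matrix computation shows that the intersection of these subspaces has dimension at most $2 d_{P'} - d_P$, so their sum has dimension at least $d_P$.

The point $x'$ may well be critical, and $\cE_{P'}$ may be singular there.
This does no harm: the induction hypothesis bounds the tangent space from below at every point, and the matrix computation is the same in the critical and non-critical cases.

\subsection{Organisation of the article}

Section~\ref{s:linear} contains the matrix computation, and Section~\ref{s:local} the $p$-adic Hodge theory.
In Section~\ref{s:global} we state the global results that we quote.
Theorem~\ref{thm:fs} is proved in Section~\ref{s:big}.
Theorem~\ref{thm:ord} and Corollary~\ref{cor:ord} are deduced in Section~\ref{s:ord}.

\subsection{Notation}

We work over a finite extension $E \subset \Qpbar$ of $\Q_p$, with ring of integers $\cO$ and uniformiser $\varpi$, that contains all conjugates of the local fields under consideration.
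Points of rigid spaces are $\Qpbar$-points.
When finitely many points are being studied, we enlarge $E$ so that they, their Galois representations and their Frobenius eigenvalues are defined over $E$.
Zariski closures carry the reduced structure.
A subset of a rigid space \emph{accumulates} at $x$ if it is Zariski dense in each member of some basis of affinoid neighbourhoods of $x$.
We write $E[\eps]$ for the dual numbers.

The Artin map sends uniformisers to geometric Frobenius elements, and we use it to identify characters of Galois groups with characters of multiplicative groups.
The cyclotomic character $\chi$ has Sen weight $1$, so a jump $h$ of the Hodge filtration corresponds to a Sen weight $-h$.
For a character $\Delta$ of $L^\times$, where $L/\Q_p$ is finite, and an embedding $\sigma \colon L \to E$, we let $\wt_\sigma(\Delta)$ be the $\sigma$-component of the derivative of $\Delta$ at $1$.
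For a Galois character this is its $\sigma$-Sen weight.
The unramified character that sends uniformisers to $\alpha$ is $\unr(\alpha)$.

\section{A lemma on Borel subalgebras}\label{s:linear}

Let $D$ be an $n$-dimensional vector space over $E$ with a complete flag
\[
  D = H_1 \supset H_2 \supset \dots \supset H_{n+1} = 0,
\]
and let $\fb \subseteq \End(D)$ be the stabiliser of this flag.
For $X \in \fb$, let $a_i(X)$ be the scalar by which $X$ acts on $H_i / H_{i+1}$.
To a subspace $W \subseteq D$ of dimension $j$ we attach the space
\begin{equation}\label{eq:bW}
  \fb(W) = \{ X \in \fb : XW \subseteq W \text{ and } \tr(X|_W) = a_1(X) + \dots + a_j(X) \}.
\end{equation}

Let $e_1, \dots, e_n$ be a basis of $D$ and put $W_j = \langle e_1, \dots, e_j \rangle$.
In this section we assume that $D = W_j \oplus H_{j+1}$ for all $j$.
Given a set of integers $I = \{ i_1, \dots, i_r \}$ with $0 = i_0 < i_1 < \dots < i_r = n$, put $n_k = i_k - i_{k-1}$ and
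\[
  d(I) = \sum_{k=1}^r \frac{n_k(n_k+1)}{2}, \qquad \fb_I = \bigcap_{i \in I} \fb(W_i).
\]

\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item We have $\dim \fb_I = d(I)$.
\item Suppose that $n_k \geq 2$. Put $j = i_{k-1} + 1$, $I' = I \cup \{ j \}$ and $W'_j = W_{j-1} \oplus \langle e_{j+1} \rangle$. Then
\[
  \dim \big( \fb_{I'} \cap \fb(W'_j) \big) = 2 d(I') - d(I).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_i$ span the line $W_i \cap H_i$.
Then $W_i = \langle f_1, \dots, f_i \rangle$ and $H_i = \langle f_i, \dots, f_n \rangle$.
In the basis $(f_i)$, the algebra $\fb$ consists of the lower triangular matrices, and the $a_i$ are the diagonal entries.
The trace condition in the definition of $\fb(W_i)$ therefore follows from the other condition.
So $\fb_I$ consists of the lower triangular matrices that are block diagonal with blocks of sizes $n_1, \dots, n_r$.
This gives (1).

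For (2), rescale $f_{j+1}$ so that $e_{j+1} \equiv f_{j+1} + c f_j \pmod{W_{j-1}}$ for some $c \in E$.
Let $X \in \fb_{I'}$.
It preserves $W_{j-1}$, with trace $a_1(X) + \dots + a_{j-1}(X)$, and
\[
  X f_j = a_j(X) f_j, \qquad X f_{j+1} = a_{j+1}(X) f_{j+1} + \sum_{i = j+2}^{i_k} X_{i,j+1} f_i .
\]
Now $X$ lies in $\fb(W'_j)$ if and only if $X e_{j+1} \equiv a_j(X) e_{j+1} \pmod{W_{j-1}}$.
Whatever the value of $c$, this says that $a_{j+1}(X) = a_j(X)$ and that $X_{i,j+1} = 0$ for $j+2 \leq i \leq i_k$.
These are $n_k - 1$ independent linear conditions on $\fb_{I'}$, and $n_k - 1 = d(I) - d(I')$.
\end{proof}

\begin{remark}
The subspace $W'_j$ fails to be transverse to $H_{j+1}$ exactly when $c = 0$.
This will be the case of a critical refinement.
It is the trace condition in \eqref{eq:bW} that prevents the dimension from jumping there.
\end{remark}

\section{Crystalline periods and first-order deformations}\label{s:local}

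In this section we explain how the spaces $\fb(W)$ arise from families of Galois representations.
Let $L / \Q_p$ be a finite extension with absolute Galois group $G_L$ and maximal unramified subfield $L_0$, and let $f = [L_0 : \Q_p]$.
We use the language of $(\varphi,\Gamma)$-modules over the Robba ring $\cR$ of $L$, as in \cite{KPX}.
Thus $D_\rig(V)$ is the module attached to a representation $V$, and $\cR(\Delta)$ is the module of rank one attached to a character $\Delta$ of $L^\times$.

\subsection{The dual exponential}

Let $V$ be a de Rham representation of $G_L$ over $E$.
By \cite[Ch.~II, Proposition 1.2.3]{Ka}, sending $w$ to the cocycle $g \mapsto \log \chi(g) \, w$ defines isomorphisms
\begin{equation}\label{eq:kato}
  D_\dR(V) \xrightarrow{\ \sim\ } H^1(L, B_\dR \otimes V), \qquad
  \Fil^0 D_\dR(V) \xrightarrow{\ \sim\ } H^1(L, B_\dR^+ \otimes V).
\end{equation}
Applying this to $\ad V$ gives the dual exponential map
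\[
  \exp^* \colon H^1(L, \ad V) \longrightarrow \Fil^0 D_\dR(\ad V),
\]
whose kernel is $H^1_g(L, \ad V)$.
Let $\widetilde V$ be a deformation of $V$ to $E[\eps]$, and let $X$ be the image of its class under $\exp^*$.
By construction there is an isomorphism
\begin{equation}\label{eq:twist}
  B_\dR^+ \otimes \widetilde V \simeq (B_\dR^+ \otimes V)[\eps]
\end{equation}
that is the identity modulo $\eps$ and under which $g \in G_L$ acts as $(1 + \eps \log \chi(g) X) \, g$.

Write $D_\dR(V) = \bigoplus_\sigma D_\sigma$, where $\sigma$ runs over the embeddings $L \to E$, and let $n = \dim V$.
Assume from now on that the Hodge filtration on each $D_\sigma$ has $n$ distinct jumps $h_{\sigma,1} < \dots < h_{\sigma,n}$.
The spaces $H_{\sigma,i} = \Fil^{h_{\sigma,i}} D_\sigma$ form a complete flag.
If $\fb_\sigma$ denotes its stabiliser, then $\Fil^0 D_\dR(\ad V) = \bigoplus_\sigma \fb_\sigma$, and we write $X = (X_\sigma)_\sigma$.
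On $\mathbb{C}_p \otimes V \simeq \bigoplus_h \mathbb{C}_p(-h) \otimes_L \gr^h D_\dR(V)$, the operator $X$ acts through $\gr X$.
Reducing \eqref{eq:twist} modulo $\Fil^1 B_\dR^+$, we find that the $\sigma$-Sen operator of $\widetilde V$ is diagonalisable with eigenvalues
\begin{equation}\label{eq:sen}
  - h_{\sigma,i} + \eps \, a_i(X_\sigma), \qquad 1 \leq i \leq n.
\end{equation}

\subsection{Deforming a period}

Assume in addition that $V$ is crystalline.
An ordering $\varphi_1, \dots, \varphi_n$ of the eigenvalues of $\varphi^f$ on $D_\cris(V)$ is a \emph{regular refinement} if, for each $j$, the product $\varphi_1 \cdots \varphi_j$ is a simple eigenvalue of $\varphi^f$ on $\bigwedge^j D_\cris(V)$.
The $\varphi_i$ are then distinct.
Fix a regular refinement, and let $W_{\sigma,j} \subseteq D_\sigma$ be the sum of the eigenlines for $\varphi_1, \dots, \varphi_j$.
The refinement is \emph{non-critical} if $D_\sigma = W_{\sigma,j} \oplus H_{\sigma,j+1}$ for all $\sigma$ and $j$.
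We do not assume this here.
Put
\begin{equation}\label{eq:Delta}
  \Delta_j = \unr(\varphi_1 \cdots \varphi_j) \prod_\sigma \sigma^{-(h_{\sigma,1} + \dots + h_{\sigma,j})} .
\end{equation}

\begin{lemma}\label{lem:period}
The space $\Hom(\cR(\Delta_j), D_\rig(\bigwedge^j V))$ is one-dimensional.
A non-zero element $\iota$ maps the $\sigma$-component of $D_\dR(\cR(\Delta_j))$ onto $\bigwedge^j W_{\sigma,j}$ for every $\sigma$, and it becomes split injective after inverting $t$.
\end{lemma}

\begin{proof}
The module $\cR(\Delta_j)$ is crystalline, with $\varphi^f$-eigenvalue $\varphi_1 \cdots \varphi_j$ and with jump $h_{\sigma,1} + \dots + h_{\sigma,j}$ at $\sigma$.
Morphisms of crystalline $(\varphi,\Gamma)$-modules are the same as morphisms of their filtered $\varphi$-modules \cite{Be1}.
The jump above is the smallest jump of $\bigwedge^j D_\sigma$, so compatibility with the filtrations is automatic.
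A $\varphi$-module of rank one over $L_0 \otimes E$ is determined by the eigenvalue of $\varphi^f$ and has endomorphism ring $E$.
By regularity, $D_\cris(\cR(\Delta_j))$ therefore occurs exactly once in $\bigwedge^j D_\cris(V)$, and it occurs as a direct summand.
All three claims follow, the last because $D[1/t] = \cR[1/t] \otimes_{L_0} D_\cris(D)$ for a crystalline module $D$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $\widetilde V$ and $\widetilde \Delta$ be deformations of $V$ and $\Delta_j$ to $E[\eps]$, and let $X$ be the image of the class of $\widetilde V$ under $\exp^*$.
Assume that:
\begin{enumerate}
\item[(a)] $\iota$ lifts to an $E[\eps]$-linear morphism $\tilde\iota \colon \cR(\widetilde \Delta) \to D_\rig(\bigwedge^j \widetilde V)$;
\item[(b)] for every $\sigma$, $\wt_\sigma(\widetilde \Delta)$ is a root of the $\sigma$-Sen polynomial of $\bigwedge^j \widetilde V$.
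\end{enumerate}
Then $X_\sigma \in \fb_\sigma(W_{\sigma,j})$ for every $\sigma$.
If the deformation $\widetilde V$ is trivial, then so is $\widetilde \Delta$.
\end{proposition}

\begin{proof}
Write $\widetilde \Delta = \Delta_j (1 + \eps \psi)$, and view $1 + \eps \psi$ as a deformation of the trivial character of $G_L$.
Let $b = (b_\sigma)_\sigma \in L \otimes E$ be the image of $\psi$ under $\exp^*$.
By \eqref{eq:sen} in rank one,
\[
  \wt_\sigma(\widetilde \Delta) = -(h_{\sigma,1} + \dots + h_{\sigma,j}) + \eps b_\sigma .
\]
By \eqref{eq:sen} again, the $\sigma$-Sen polynomial of $\bigwedge^j \widetilde V$ is a product of linear factors indexed by the subsets of $\{1, \dots, n\}$ of size $j$.
At $\wt_\sigma(\widetilde \Delta)$, every factor other than the one indexed by $\{1, \dots, j\}$ takes a value in $E[\eps]^\times$.
So (b) gives
\begin{equation}\label{eq:trace}
  b_\sigma = a_1(X_\sigma) + \dots + a_j(X_\sigma).
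\end{equation}

Next we apply to $\tilde\iota$ Berger's tensor functor $W_\dR$ from $(\varphi,\Gamma)$-modules to $B_\dR$-representations \cite{Be2}.
It sends $D_\rig(V')$ to $B_\dR \otimes V'$, and a crystalline module $D$ to $B_\dR \otimes_L D_\dR(D)$.
By \eqref{eq:twist} for $1 + \eps\psi$, the module $W_\dR(\cR(\widetilde \Delta))$ has a generator $u$ which lifts a generator of $D_\dR(\cR(\Delta_j))$ and satisfies $g u = (1 + \eps \log \chi(g) b) u$.
Using \eqref{eq:twist} for $\widetilde V$, write $\tilde\iota(u) = w + \eps w'$ with $w, w' \in B_\dR \otimes \bigwedge^j V$.
By Lemma~\ref{lem:period}, $w$ lies in $D_\dR(\bigwedge^j V)$ and its component $w_\sigma$ spans $\bigwedge^j W_{\sigma,j}$.
Let $X$ act on exterior powers as a derivation.
The equivariance of $\tilde\iota$ then reads
\[
  g w' - w' = \log \chi(g) \, (b - X) w \qquad (g \in G_L).
\]
The first map in \eqref{eq:kato} is injective, so $X w = b w$.
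This means that $X_\sigma$ preserves $W_{\sigma,j}$ and has trace $b_\sigma$ on it.
With \eqref{eq:trace}, we obtain $X_\sigma \in \fb_\sigma(W_{\sigma,j})$.

Finally, suppose that $\widetilde V = V[\eps]$.
Composing $\tilde\iota$ with a retraction of $\iota[1/t]$ gives a morphism $\cR(\widetilde \Delta)[1/t] \to \cR(\Delta_j)[1/t][\eps]$.
It is the identity modulo $\eps$, hence an isomorphism.
So $1 + \eps \psi$ is crystalline and its $\varphi$-module is trivial.
Its only Hodge jump is $0$, because it is an extension of the trivial character by itself.
Therefore $\psi = 0$.
\end{proof}

\subsection{Periods in families}

Hypothesis (a) will be supplied by the next lemma.

\begin{lemma}\label{lem:family}
Let $Y$ be a reduced affinoid and let $D$ be a family of $(\varphi,\Gamma)$-modules over $Y$.
\begin{enumerate}
\item The set of $y \in Y$ with $H^0(D_y) \neq 0$ is Zariski closed.
\item Assume that this set is all of $Y$, and that $\dim H^0(D_x) = 1$ at a point $x$. If $\widetilde D$ is the pullback of $D$ along a tangent vector at $x$, then $H^0(\widetilde D) \to H^0(D_x)$ is surjective.
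\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Theorems 4.4.3 and 4.4.5]{KPX}, there is a complex $C^0 \to C^1 \to C^2$ of finite projective $\cO(Y)$-modules that computes the cohomology of $D$ after any affinoid base change.
The set in (1) is the locus where $C^0 \to C^1$ is not injective on fibres, and this locus is closed.

For (2), shrink $Y$ around $x$ and remove acyclic summands, so that the $C^i$ are free and the differentials vanish at $x$.
Then $C^0$ has rank one.
The map $C^0 \to C^1$ has a kernel on every fibre, so it vanishes on every fibre.
Since $Y$ is reduced, it is zero.
Hence $H^0(\widetilde D) = C^0 \otimes E[\eps]$, which surjects onto $H^0(D_x)$.
\end{proof}

\section{Automorphic forms and Galois representations}\label{s:global}

We now fix the global setting, and record what we need about classical points, about the eigenvariety of a Borel subgroup, and about Selmer groups.

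\subsection{The global setting}\label{ss:setting}

Let $F / F^+$ and $G$ be as in the introduction.
Let $S$ be a finite set of finite places of $F^+$, all split in $F$, that contains the places above $p$.
For $v \in S$ choose a place $\tilde v \mid v$ of $F$.
For $v \mid p$ put $L_v = F_{\tilde v}$, let $q_v$ be the size of its residue field, and let $\val_v$ be the valuation of $\Qpbar$ with $\val_v(\varpi_v) = 1$ for a uniformiser $\varpi_v$ of $L_v$.
Let $\Sigma_v$ be the set of embeddings $L_v \to E$ and put $\Sigma = \coprod_v \Sigma_v$.
We identify $G_p = G(F^+ \otimes \Q_p)$ with $\prod_{v \mid p} \GL_n(L_v)$, and let $T \subseteq B$ be the diagonal torus and the upper triangular Borel subgroup.

A standard parabolic subgroup $P = MN$ is described by the sets
\[
  I_v = \{ n_{v,1}, \ n_{v,1} + n_{v,2}, \ \dots, \ n \} \qquad (v \mid p),
\]
and $d_P = \sum_v |\Sigma_v| \, d(I_v)$.
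For $a \in L_v^\times$, let $z_{v,j}(a) \in \GL_n(L_v)$ be the diagonal matrix whose first $j$ entries are $a$ and whose other entries are $1$.
The maps $z_{v,j}$ with $j \in I_v$ identify the centre $Z$ of $M$ with $\prod_v \prod_{j \in I_v} L_v^\times$.
Giving a character $\delta$ of $Z$ is thus the same as giving the characters
\[
  \Delta_{v,j}(\delta) = (\delta \circ z_{v,j}) \, \chi^{-j(j-1)/2} \qquad (v \mid p, \ j \in I_v).
\]

Fix a compact open subgroup $K^p = \prod_{v \nmid p} K_v$ of $G(\A_{F^+}^{p,\infty})$ with $K_v$ hyperspecial for $v \notin S$.
We take it small enough that $\prod_{v \mid p} \GL_n(\cO_{L_v})$ acts freely on the profinite set
\[
  Y_G = G(F^+) \backslash G(\A_{F^+}^\infty) / K^p .
\]
Let $\Pi$ be the Banach space of continuous functions $Y_G \to E$, with $G_p$ acting by right translation.
After fixing an isomorphism $\Qpbar \simeq \mathbb{C}$, its locally algebraic vectors are
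\begin{equation}\label{eq:lalg}
  \Pi^{\mathrm{lalg}} \otimes_E \Qpbar \simeq \bigoplus_\pi (\pi^{p,\infty})^{K^p} \otimes \pi_p \otimes V_\pi .
\end{equation}
Here $\pi$ runs with multiplicity over the automorphic representations of $G$, and $V_\pi$ is an irreducible algebraic representation determined by $\pi_\infty$ \cite[\S 3.2]{Em1}.
We write $(\mu_{\sigma,1} \geq \dots \geq \mu_{\sigma,n})_{\sigma \in \Sigma}$ for its highest weight.

Let $G_{F,S}$ be the Galois group of the maximal extension of $F$ unramified outside $S$.
A representation $\rho$ of $G_{F,S}$ is \emph{conjugate self-dual} if $\rho^c \simeq \rho^\vee \otimes \chi^{1-n}$.
We write $\rho_v$ for its restriction to $G_{L_v}$.
The next theorem combines base change \cite{La} with the construction of Galois representations and local-global compatibility; see \cite[\S 1]{NT1} and \cite{Ca1,Ca2}.

\begin{theorem}\label{thm:galois}
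To each $\pi$ contributing to \eqref{eq:lalg} there is attached a semisimple conjugate self-dual representation $\rho_\pi \colon G_{F,S} \to \GL_n(\Qpbar)$ with the following properties.
\begin{enumerate}
\item At every finite place $v$ split in $F$, its Weil--Deligne representation corresponds to $\pi_v \otimes |\det|^{(1-n)/2}$, up to semisimplification.
\item For $v \mid p$, it is de Rham at $\tilde v$ with jumps $h_{\sigma,i} = i - 1 - \mu_{\sigma,i}$.
\item If $\rho_\pi$ is irreducible, it is attached to a regular algebraic conjugate self-dual cuspidal representation of $\GL_n(\A_F)$, and its Weil--Deligne representations at all finite places are pure.
\end{enumerate}
\end{theorem}

Let $\fX^\ps$ be the rigid space of conjugate self-dual $n$-dimensional pseudorepresentations of $G_{F,S}$ \cite{Ch3}.
Let $\fX \subseteq \fX^\ps$ be the locus where the restriction to $\Gal(\overline F / F(\zeta_{p^\infty}))$ is absolutely irreducible.
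It is Zariski open, since it is defined by the non-vanishing of $\det(\tr \rho(g_a g_b))_{a,b}$ for some $n^2$ elements $g_a$ of this subgroup.
Over $\fX$, the universal pseudorepresentation comes from a representation with values in an Azumaya algebra \cite{Ch3}.
\'Etale locally it therefore comes from a family of representations.

\subsection{Classical points}

Let $N_0$ be the group of integral points of $N$, and put $Z^+ = \{ z \in Z : z N_0 z^{-1} \subseteq N_0 \}$.
This monoid acts on $\Pi^{N_0}$ by the operators
\[
  U_z = \sum_{u \in N_0 / z N_0 z^{-1}} u z ,
\]
which have norm at most $1$.
When $P = B$ we write $N_B$, $N_{B,0}$ and $T^+$ for these groups and this monoid.
Since $Z$ centralises $M$, the two possible meanings of $U_z$ for $z \in Z^+$ agree on $\Pi^{N_{B,0}}$.
Let $\Iw \subset G_p$ be the standard Iwahori subgroup.

A \emph{classical point} is a pair $x = (\rho_\pi, \delta) \in \fX^\ps \times \widehat T$, where $\pi$ contributes to \eqref{eq:lalg} and $\delta$ is a system of eigenvalues of $(U_z)_{z \in T^+}$ on $\pi_p^{\Iw} \otimes V_\pi^{N_B}$.
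We write $x_P = (\rho_\pi, \delta|_Z)$.
The space $\pi_p^\Iw$ is described by the Jacquet module of $\pi_p$.
In particular the $U_z$ act invertibly on it, and its dimension is at most $\prod_{v \mid p} n!$.
This description and Theorem~\ref{thm:galois} show that $\rho_{\pi,v}$ is semistable, and that
\[
  \Delta_{v,j}(\delta) = \unr(\varphi_{v,1} \cdots \varphi_{v,j}) \prod_{\sigma \in \Sigma_v} \sigma^{-(h_{\sigma,1} + \dots + h_{\sigma,j})}
\]
for an ordering $\varphi_{v,1}, \dots, \varphi_{v,n}$ of its Frobenius eigenvalues, in agreement with \eqref{eq:Delta}.
Suppose that no ratio of two of these eigenvalues equals $q_v$.
Then $\rho_{\pi,v}$ is crystalline, $\pi_v$ is an irreducible unramified principal series, and every ordering at $v$ arises from a classical point.

\begin{definition}\label{def:good}
A classical point is \emph{regular} if, for every $v \mid p$, the representation $\rho_{\pi,v}$ is crystalline and $(\varphi_{v,i})_i$ is a regular refinement.
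It is \emph{regular non-critical} if moreover these refinements are non-critical.
It is \emph{good} if it is regular non-critical and
\begin{equation}\label{eq:good}
  \val_v(\varphi_{v,i+1}) > \val_v(q_v \varphi_{v,i}) \qquad (v \mid p, \ 1 \leq i < n).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:twin}
Let $x = (\rho, \delta)$ be a classical point satisfying \eqref{eq:good}.
Then $x$ is regular.
For any $v \mid p$ and $1 \leq j < n$, exchanging $\varphi_{v,j}$ and $\varphi_{v,j+1}$ gives a regular classical point $x' = (\rho, \delta')$, and $\Delta_{w,i}(\delta') = \Delta_{w,i}(\delta)$ for all $(w,i) \neq (v,j)$.
\end{lemma}

\begin{proof}
By \eqref{eq:good} no ratio of eigenvalues at a place $w \mid p$ equals $q_w$.
So $\rho$ is crystalline above $p$ and $x'$ is classical.
The valuations of the eigenvalues increase strictly.
Hence, among the subsets of size $i$ of $\{1, \dots, n\}$, the subset $\{1, \dots, i\}$ is the only one for which the product of the eigenvalues has the smallest valuation.
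Similarly $\{1, \dots, j-1, j+1\}$ is the only subset of size $j$ with the second smallest valuation: every subset other than $\{1, \dots, j\}$, written in increasing order, dominates it term by term.
So $x$ and $x'$ are regular.
The last assertion is clear from the formula for $\Delta_{w,i}$.
\end{proof}

\subsection{The eigenvariety of a Borel subgroup}

\begin{proposition}\label{prop:borel}
There is a reduced closed subspace $\cE \subseteq \fX^\ps \times \widehat T$, equidimensional of dimension $d_B = n [F^+ : \Q]$, that contains all classical points.
The good points accumulate in $\cE$ at every classical point.
\end{proposition}

\begin{proof}
We take for $\cE$ the eigenvariety of \cite{Em1}, twisted by the modulus character of $B$ to match our normalisation of $U_z$.
The first sentence is then standard, and so are the following two facts; see \cite[\S 2]{NT1}, \cite[\S 3]{BHS1} and \cite[Theorem 4.4.5]{Em2}.
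\begin{enumerate}
\item[(i)] Let $T_0$ be the maximal compact subgroup of $T$. Every point of $\cE$ has a basis of affinoid neighbourhoods $Y$ such that $Y$ is finite over a connected open affinoid $\Omega \subseteq \widehat{T_0}$, and each irreducible component of $Y$ surjects onto $\Omega$.
\item[(ii)] Given a bound on the slopes $s_{v,j} = \val_v \delta(z_{v,j}(\varpi_v))$, a point $(\rho,\delta)$ of $\cE$ is classical if $\delta|_{T_0}$ is an algebraic weight $\mu$ whose gaps $\mu_{\sigma,i} - \mu_{\sigma,i+1}$ are all large enough.
\end{enumerate}

Let $Y$ be such a neighbourhood of a classical point.
The slopes are non-negative, and on $Y$ they are bounded by some constant $s$.
The affinoid $\Omega$ contains an algebraic weight.
So the algebraic weights whose gaps exceed any given bound are Zariski dense in $\Omega$, and their preimages are Zariski dense in $Y$ \cite[Lemme 6.2.8]{Ch1}.
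By (ii), it remains to see that a classical point of $Y$ is good if all its gaps exceed $2s + [F^+ : \Q]$.

Put $s_{v,0} = 0$.
Then $\val_v(\varphi_{v,i}) = \sum_{\sigma \in \Sigma_v} h_{\sigma,i} + s_{v,i} - s_{v,i-1}$.
Since $\val_v(q_v) = [L_v : \Q_p]$, the inequalities \eqref{eq:good} hold, and the point is regular by Lemma~\ref{lem:twin}.
By weak admissibility, the sum over $\sigma \in \Sigma_v$ of the Hodge jumps of $W_{\sigma,j}$ is at most
\[
  \val_v(\varphi_{v,1} \cdots \varphi_{v,j}) = s_{v,j} + \sum_{\sigma \in \Sigma_v} (h_{\sigma,1} + \dots + h_{\sigma,j}).
\]
If some $W_{\sigma,j}$ met $H_{\sigma,j+1}$ non-trivially, this would force $h_{\sigma,j+1} - h_{\sigma,j} \leq s_{v,j}$, which is false.
So the point is non-critical.
\end{proof}

\subsection{Adjoint Selmer groups}

Let $\rho = \rho_\pi$ be a point of $\fX$.
Its self-duality extends $\ad \rho$ to a representation of $\Gal(\overline F / F^+)$.
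Thorne \cite{Th} proves that $H^1_f(F^+, \ad \rho) = 0$ whenever $\rho$ is attached to a regular algebraic polarisable cuspidal representation of $\GL_n(\A_F)$ and is irreducible over $F(\zeta_{p^\infty})$.
By Theorem~\ref{thm:galois}~(3), this applies to our $\rho$.
Restricting deformations to the groups $G_{L_v}$ and applying $\exp^*$ gives a linear map
\[
  \kappa \colon T_\rho \fX \longrightarrow \bigoplus_{\sigma \in \Sigma} \fb_\sigma .
\]

\begin{proposition}\label{prop:selmer}
The map $\kappa$ is injective.
\end{proposition}

\begin{proof}
As $\rho$ is absolutely irreducible, a tangent vector is the same as a conjugate self-dual deformation of $\rho$ to $E[\eps]$.
It is given by a $\Gal(F/F^+)$-invariant class in $H^1(G_{F,S}, \ad \rho)$, that is, by a class in $H^1(F^+, \ad \rho)$ unramified outside $S$.
By purity, $H^0(F_{\tilde v}, \ad \rho(1)) = 0$ for $v \in S$ prime to $p$, and $D_\cris(\ad \rho_v(1))^{\varphi = 1} = 0$ for $v \mid p$.
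So $H^1 = H^1_f$ at the former places and $H^1_g = H^1_f$ at the latter \cite[\S 3]{BK}.
A class in $\ker \kappa$ lies in $H^1_g$ at every $v \mid p$.
It therefore lies in $H^1_f(F^+, \ad \rho)$, which is zero.
\end{proof}

\section{Big eigenvarieties}\label{s:big}

In this section we define the two big eigenvarieties, bound their tangent spaces, and carry out the induction on $P$.

\subsection{The Galois side}

\begin{definition}\label{def:XP}
Let $\cX_P \subseteq \fX \times \widehat Z$ be the set of points $(\rho, \delta)$ such that, for all $v \mid p$ and $j \in I_v$:
\begin{enumerate}
\item there is a non-zero morphism $\cR(\Delta_{v,j}(\delta)) \to D_\rig(\bigwedge^j \rho_v)$;
\item for every $\sigma \in \Sigma_v$, $\wt_\sigma(\Delta_{v,j}(\delta))$ is a root of the $\sigma$-Sen polynomial of $\bigwedge^j \rho_v$.
\end{enumerate}
\end{definition}

This set is Zariski closed.
Indeed, we may check this \'etale locally, where there is a family of representations.
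Condition (1) is then closed by Lemma~\ref{lem:family}~(1), and condition (2) is closed because Sen polynomials vary analytically.
We give $\cX_P$ the reduced structure.

\begin{proposition}\label{prop:tangent}
Let $x = (\rho, \delta)$ be a regular classical point with $\rho \in \fX$, and let $W_{\sigma,j}$ be the subspaces attached to its refinements.
Then $x_P \in \cX_P$.
The composite
\[
  T_{x_P} \cX_P \longrightarrow T_\rho \fX \xrightarrow{\ \kappa\ } \bigoplus_{\sigma \in \Sigma} \fb_\sigma
\]
is injective, and its image is contained in $\bigoplus_{v \mid p} \bigoplus_{\sigma \in \Sigma_v} \bigcap_{j \in I_v} \fb_\sigma(W_{\sigma,j})$.
If $x$ is non-critical, then $\dim T_{x_P} \cX_P \leq d_P$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:period} and \eqref{eq:Delta} show that $x_P \in \cX_P$.
Choose an affinoid \'etale neighbourhood $Y$ of $x_P$ in $\cX_P$ that carries a family of representations $\rho_Y$, and let $\delta_Y$ be the universal character of $Z$ over $Y$.
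The affinoid $Y$ is reduced.
A tangent vector at $x_P$ gives deformations $(\tilde\rho, \tilde\delta)$ of $(\rho, \delta|_Z)$, obtained by pulling back $(\rho_Y, \delta_Y)$.

Fix $v \mid p$ and $j \in I_v$, and consider the family $D_\rig(\bigwedge^j \rho_{Y,v}) \otimes \cR(\Delta_{v,j}(\delta_Y)^{-1})$.
Its $H^0$ is non-zero at every point by the definition of $\cX_P$, and is one-dimensional at $x_P$ by Lemma~\ref{lem:period}.
So Lemma~\ref{lem:family}~(2) shows that $\tilde\rho_v$ and $\Delta_{v,j}(\tilde\delta)$ satisfy hypothesis (a) of Proposition~\ref{prop:local}.
The value of the $\sigma$-Sen polynomial of $\bigwedge^j \rho_{Y,v}$ at $\wt_\sigma(\Delta_{v,j}(\delta_Y))$ is a function on $Y$ that vanishes at every point.
It is therefore zero, which gives hypothesis (b).

Proposition~\ref{prop:local} now gives the assertion about the image.
It also shows that $\tilde\delta$ is trivial if $\tilde\rho$ is, so the first map of the composite is injective.
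The second is injective by Proposition~\ref{prop:selmer}.
The final bound is Lemma~\ref{lem:linear}~(1).
\end{proof}

\subsection{The automorphic side}

For the application to Hecke algebras we need to take Zariski closures inside arbitrary open subsets.

\begin{definition}
Let $\cU \subseteq \fX \times \widehat Z$ be an admissible open subset.
We write $\cE_P(\cU)$ for the Zariski closure in $\cU$ of the set of points $x_P \in \cU$ with $x$ classical.
We put $\cE_P = \cE_P(\fX \times \widehat Z)$.
\end{definition}

\begin{lemma}\label{lem:gooddense}
The points $x_P \in \cU$ with $x$ good are Zariski dense in $\cE_P(\cU)$.
Consequently $\cE_P(\cU) \subseteq \cX_P$, and every irreducible component of $\cE_P(\cU)$ contains a point $x_P$, with $x$ good, at which $\cE_P(\cU)$ is smooth.
\end{lemma}

\begin{proof}
Let $Y \subseteq \cU$ be a Zariski closed subset containing these points.
The preimage of $\cU$ in $\cE$ is open.
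The preimage of $Y$ is closed in it and contains all its good points.
By Proposition~\ref{prop:borel} it contains all its classical points, which proves the density.
The inclusion in $\cX_P$ follows from Proposition~\ref{prop:tangent}.
Finally, given an irreducible component, the union of the other components and of the singular locus is a proper closed subset of the reduced space $\cE_P(\cU)$.
It cannot contain all the good points.
\end{proof}

\subsection{Induction on the parabolic}

\begin{theorem}\label{thm:main}
For every standard parabolic subgroup $P$ and every admissible open $\cU \subseteq \fX \times \widehat Z$, all irreducible components of $\cE_P(\cU)$ have dimension $d_P$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:gooddense}, it suffices to show that $\dim T_{x_P} \cE_P(\cU) = d_P$ for every good point $x = (\rho, \delta)$ with $x_P \in \cU$.
The inequality $\leq$ holds by Proposition~\ref{prop:tangent}.
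We prove the opposite inequality by induction on $d_P$, for all $\cU$ simultaneously.

If $P = B$, Proposition~\ref{prop:borel} shows that $\cE_B(\cU)$ contains a neighbourhood of $x$ in $\cE$.
So its tangent space has dimension at least $d_B$.

Suppose that $P \neq B$.
Choose a place $v$ and a block of $P$ at $v$ of size at least $2$, and let $j$ be the first index of that block.
Let $P' \subset P$ be the parabolic subgroup with $I'_v = I_v \cup \{ j \}$ and $I'_w = I_w$ for $w \neq v$.
Let $Z' \supset Z$ be the centre of its Levi factor, and let $\cU'$ be the preimage of $\cU$ in $\fX \times \widehat{Z'}$.
Restriction of characters induces a morphism
\[
  r \colon \cE_{P'}(\cU') \longrightarrow \cE_P(\cU)
\]
over $\fX$.
Let $x'$ be the regular classical point obtained from $x$ by exchanging $\varphi_{v,j}$ and $\varphi_{v,j+1}$.
Since $j \notin I_v$, Lemma~\ref{lem:twin} gives $x'_P = x_P$.
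Hence $x_{P'}$ and $x'_{P'}$ both lie in $\cE_{P'}(\cU')$, and $r$ sends both to $x_P$.

Let $Q$, $Q_1$ and $Q_2$ be the images in $\bigoplus_\sigma \fb_\sigma$ of
\[
  T_{x_P} \cE_P(\cU), \qquad T_{x_{P'}} \cE_{P'}(\cU'), \qquad T_{x'_{P'}} \cE_{P'}(\cU'),
\]
under the projection to $T_\rho \fX$ followed by $\kappa$.
Since $r$ is a morphism over $\fX$, we have $Q_1 + Q_2 \subseteq Q$.
By induction, $\cE_{P'}(\cU')$ is equidimensional of dimension $d_{P'}$, so all its tangent spaces have dimension at least $d_{P'}$.
It is contained in $\cX_{P'}$, and Proposition~\ref{prop:tangent} applies for $P'$ to both $x$ and $x'$.
The injectivity statement gives
\[
  \dim Q_1 \geq d_{P'}, \qquad \dim Q_2 \geq d_{P'} .
\]

Now let $X \in Q_1 \cap Q_2$.
We use the notation of Section~\ref{s:linear} for each space $D_\sigma$, with a basis of Frobenius eigenvectors ordered according to $x$.
This is allowed because $x$ is non-critical.
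As $X \in Q_1$, Proposition~\ref{prop:tangent} gives $X_\sigma \in (\fb_\sigma)_{I'_w}$ for all $w$ and all $\sigma \in \Sigma_w$.
As $X \in Q_2$, it gives $X_\sigma \in \fb_\sigma(W'_{\sigma,j})$ for $\sigma \in \Sigma_v$.
By Lemma~\ref{lem:linear},
\[
  \dim (Q_1 \cap Q_2) \leq |\Sigma_v| \big( 2 d(I'_v) - d(I_v) \big) + \sum_{w \neq v} |\Sigma_w| \, d(I_w) = 2 d_{P'} - d_P .
\]
Therefore $\dim Q \geq \dim Q_1 + \dim Q_2 - \dim (Q_1 \cap Q_2) \geq d_P$.
\end{proof}

\begin{corollary}\label{cor:smooth}
Let $x$ be a regular non-critical classical point with $x_P \in \cU$.
Then $\cX_P$ is smooth of dimension $d_P$ at $x_P$, and it coincides with $\cE_P(\cU)$ in a neighbourhood of $x_P$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} and Proposition~\ref{prop:tangent},
\[
  d_P = \dim_{x_P} \cE_P(\cU) \leq \dim_{x_P} \cX_P \leq \dim T_{x_P} \cX_P \leq d_P .
\]
So the local ring of $\cX_P$ at $x_P$ is regular, and it has no proper quotient of the same dimension.
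\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fs}]
The dimension is given by Theorem~\ref{thm:main}.
Every irreducible component of $\cE_P$ contains the image of a good point, where $\cE_P$ and $\cX_P$ agree locally by Corollary~\ref{cor:smooth}.
So it is an irreducible component of $\cX_P$.
The same corollary gives the smoothness and the local equality at any regular non-critical point $x$.
Applied to small affinoid neighbourhoods $\cU$ of $x_P$, it shows that classical points are Zariski dense in the connected component of $\cX_P \cap \cU$ through $x_P$.
This is the accumulation property.
\end{proof}

\section{Nearly ordinary Hecke algebras}\label{s:ord}

It remains to compare $\TT_P$ with the spaces of Section~\ref{s:big}.
A set can be Zariski dense in the spectrum of a complete local ring without being dense in its rigid generic fibre.
For this reason we place the Hecke algebra between the automorphic and the Galois eigenvarieties, and only then take dimensions.

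\subsection{The Hecke algebra}\label{ss:hecke}

For $m \geq 1$, let $J_m \subseteq \prod_v \GL_n(\cO_{L_v})$ be the group of elements congruent modulo $p^m$ to an element of $N_0$.
The finite modules $C(Y_G / J_m, \cO / \varpi^k)$ carry commuting actions of the $U_z$, for $z \in Z^+$, and of the spherical Hecke operators at the places outside $S$ that split in $F$.
Put $z_P = \prod_v \prod_{j \in I_v} z_{v,j}(\varpi_v)$.
On each of these modules $U_{z_P}^{i!}$ converges to an idempotent $e_P$ as $i \to \infty$.
In the limit, $e_P$ is a continuous projector on $\Pi^{N_0}$.

We define $\TT_P$ to be the inverse limit, over $m$ and $k$, of the $\cO$-algebras generated by all these operators on $e_P \, C(Y_G / J_m, \cO / \varpi^k)$.
It is a profinite ring that acts faithfully on $e_P \Pi^{N_0}$, so it is flat over $\cO$.
It is the product of its localisations at open maximal ideals.
Every element of $Z^+$ divides a power of $z_P$, so $z \mapsto U_z$ extends to a continuous character $Z \to \TT_P^\times$.
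By Theorem~\ref{thm:galois} and the gluing of pseudorepresentations \cite{Ch3}, $\TT_P$ also carries a conjugate self-dual pseudorepresentation of $G_{F,S}$.
Its characteristic polynomials at Frobenius elements are the Hecke polynomials.

Fix an open maximal ideal $\m$, and enlarge $E$ so that its residue field is $\cO / \varpi$.
Let $R$ be the universal deformation ring of the pair formed by the residual conjugate self-dual pseudorepresentation and the residual character of $Z$.
It is a complete Noetherian local ring, and it surjects onto $\TT_{P,\m}$.
Its generic fibre $(\Spf R)^\rig$ is an admissible open subset of $\fX^\ps \times \widehat Z$.

\subsection{Density of good points}

The next proposition rests on the density of locally algebraic vectors; compare \cite{EP,BD1}.

\begin{proposition}\label{prop:orddense}
If $x$ is classical and $x_P \in (\Spf R)^\rig$, then $x_P$ is a point of $\TT_{P,\m}$.
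The points of this form with $x$ good are Zariski dense in $\Spec \TT_{P,\m}$.
\end{proposition}

\begin{proof}
A classical point $x = (\rho,\delta)$ comes from an eigenvector in $\Pi^{N_{B,0}} \subseteq \Pi^{N_0}$.
If $x_P \in (\Spf R)^\rig$, then $\delta(z_P)$ is a unit, so this eigenvector is fixed by $e_P$.
This proves the first assertion.

Let $\tau \in R$ vanish at $x_P$ for every good $x$ with $x_P \in (\Spf R)^\rig$.
The pullback of $\tau$ is an analytic function on an open subset of $\cE$.
By Proposition~\ref{prop:borel}, $\tau$ therefore vanishes at $x_P$ for every classical $x$ with $x_P \in (\Spf R)^\rig$.
We must show that the image of $\tau$ in the direct factor $\TT_{P,\m}$ of $\TT_P$ is nilpotent.
We denote this image by $\tau$ as well.

Let $\mathbf{G} = \prod_v \Res_{L_v / \Q_p} \GL_n$, and let $\mathbf{N} \subseteq \mathbf{G}$ be the unipotent subgroup with $\mathbf{N}(\Q_p) = N$.
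Let $J \supseteq \Iw$ be the standard parahoric subgroup attached to $P$.
Consider the algebra $\cA \subseteq \Pi^{N_0}$ of functions $\phi$ such that, for every $y \in Y_G$, the function $g \mapsto \phi(yg)$ on $J$ comes from a regular function on $(\mathbf{G} / \mathbf{N})_E$.
It contains the characteristic functions of the $J$-orbits.
It separates the points of $Y_G / N_0$, because $J$ acts freely, $J \cap N = N_0$, and $\mathbf{G} / \mathbf{N}$ is quasi-affine.
By the non-archimedean Stone--Weierstrass theorem, $\cA$ is dense in $\Pi^{N_0}$.
So $e_P \cA$ is dense in $e_P \Pi^{N_0}$.

By \eqref{eq:lalg},
\[
  \cA \otimes_E \Qpbar \simeq \bigoplus_\pi (\pi^{p,\infty})^{K^p} \otimes \pi_p^J \otimes V_\pi^N .
\]
Each summand is finite-dimensional and stable under the Hecke operators, hence under $e_P$.
The spherical operators act on it by scalars, and $Z$ acts on $V_\pi^N$ by a character.
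So on the image of $e_P$ in this summand, $\TT_P$ acts through endomorphisms of a subspace of $\pi_p^J$.
This subspace has dimension at most $c = \prod_{v \mid p} n!$.

Every system of eigenvalues of $(U_z)_{z \in Z^+}$ on $\pi_p^J \subseteq \pi_p^\Iw$ extends to a system of eigenvalues of the commuting family $(U_z)_{z \in T^+}$ on $\pi_p^\Iw$.
Hence all the characters of $\TT_P$ that occur in $e_P \cA$ have the form $x_P$ with $x$ classical.
They all kill $\tau$.
It follows that $\tau^c$ kills $e_P \cA$, and so $\tau^c = 0$.
\end{proof}

\subsection{The dimension formula}

Let $(\Spec R[1/p])^{\mathrm{irr}}$ be the open subset of $\Spec R[1/p]$ on which the restriction of the pseudorepresentation to $\Gal(\overline F / F(\zeta_{p^\infty}))$ is absolutely irreducible.
The characters $\Delta_{v,j}$ take values in $R^\times$, so they may be viewed as characters of $G_{L_v}$.
Call a geometric point $(\rho, \delta)$ of this open subset \emph{$P$-nearly ordinary} if each $\rho_v$ has a flag of subrepresentations $(V_{v,j})_{j \in I_v}$ with
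\[
  \dim V_{v,j} = j, \qquad \det V_{v,j} = \Delta_{v,j}(\delta).
\]
These points form a closed subset $\cN$ of $(\Spec R[1/p])^{\mathrm{irr}}$.
Indeed, \'etale locally the pseudorepresentation comes from a representation, and $\cN$ is then the image of a closed subscheme of a product of flag varieties.
The following statement contains Theorem~\ref{thm:ord}.

\begin{theorem}\label{thm:ordprecise}
Let $C$ be an irreducible component of $\Spec \TT_{P,\m}$ such that $C^{\mathrm{irr}} = C \cap (\Spec R[1/p])^{\mathrm{irr}}$ is non-empty.
Then $\dim C = 1 + d_P$, and $C^{\mathrm{irr}}$ is an irreducible component of $\cN$.
\end{theorem}

\begin{proof}
Let $x = (\rho, \delta)$ be a good point with $x_P \in (\Spec R[1/p])^{\mathrm{irr}}$.
For $j \in I_v$, the character $\Delta_{v,j}(\delta)$ is unitary.
Since $x$ is non-critical, this says that the submodule of $D_\cris(\rho_v)$ with eigenvalues $\varphi_{v,1}, \dots, \varphi_{v,j}$ has equal Hodge and Newton numbers.
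It therefore comes from a subrepresentation, whose determinant is $\Delta_{v,j}(\delta)$.
So $x_P \in \cN$.
By Proposition~\ref{prop:orddense}, $\cN$ contains the whole of $\Spec \TT_{P,\m} \cap (\Spec R[1/p])^{\mathrm{irr}}$.

Put $\cU = (\Spf R)^\rig \cap (\fX \times \widehat Z)$.
Let $\mathcal{T}^\rig$ and $\cN^\rig$ be the closed analytic subsets of $\cU$ defined by $\TT_{P,\m}$ and by $\cN$.
Then
\[
  \cE_P(\cU) \subseteq \mathcal{T}^\rig \subseteq \cN^\rig \subseteq \cX_P .
\]
The first inclusion follows from the first assertion of Proposition~\ref{prop:orddense}, and we have just proved the second.
The third holds because, at a point of $\cN$, the character $\Delta_{v,j}(\delta)$ is a subrepresentation of $\bigwedge^j \rho_v$.

By Proposition~\ref{prop:orddense}, there is a good point $x$ such that $x_P$ lies in $C^{\mathrm{irr}}$ and on no other component of $\Spec \TT_{P,\m}$.
By Corollary~\ref{cor:smooth}, all four spaces above have dimension $d_P$ at $x_P$.
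For a quotient $R'$ of $R$, the completed local rings of $\Spec R'[1/p]$ and of $(\Spf R')^\rig$ at corresponding points are the same \cite[Lemma 7.1.9]{dJ}.
So $C^{\mathrm{irr}}$ and $\cN$ both have dimension $d_P$ at $x_P$, and $C^{\mathrm{irr}}$ is an irreducible component of $\cN$.
Finally, $C$ is the spectrum of a complete Noetherian local domain, and $x_P$ is a prime of height $d_P$ in it with one-dimensional quotient.
Such a domain is catenary, so $\dim C = 1 + d_P$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ord}]
By Proposition~\ref{prop:orddense}, every irreducible component of $\Spec \TT_{P,\m}$ contains the image of a good point $(\rho, \delta)$.
The representation $\rho$ is irreducible because its reduction is.
By Theorem~\ref{thm:ordprecise}, it is enough to show that $\rho$ stays irreducible on $H = \Gal(\overline F / F(\zeta_{p^\infty}))$.

The restriction $\rho|_H$ is semisimple, so we must show that $(\ad \rho)^H$ is a line.
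This space is a semisimple representation of the abelian group $\Gal(F(\zeta_{p^\infty}) / F)$, in which the trivial character occurs once.
Let $\eta$ be any character occurring in it.
Then $\rho \simeq \rho \otimes \eta$, so $\eta$ has finite order.
It is crystalline at the places $\tilde v$ above $p$, being a subrepresentation of $\ad \rho$.
So it is unramified there.
If $L_v / \Q_p$ is unramified, then $F(\zeta_{p^\infty}) / F$ is totally ramified at $\tilde v$.
Hence $\eta = 1$.
\end{proof}

\begin{thebibliography}{BHS19}

\bibitem[BSW21]{BW} D. Barrera Salazar and C. Williams, \emph{Parabolic eigenvarieties via overconvergent cohomology}, Math. Z. 299 (2021); arXiv:2007.11334.

\bibitem[BC09]{BC} J. Bella\"iche and G. Chenevier, \emph{Families of Galois representations and Selmer groups}, Ast\'erisque 324 (2009).

\bibitem[Ber08a]{Be1} L. Berger, \emph{\'Equations diff\'erentielles $p$-adiques et $(\varphi,N)$-modules filtr\'es}, Ast\'erisque 319 (2008).

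\bibitem[Ber08b]{Be2} L. Berger, \emph{Construction de $(\varphi,\Gamma)$-modules: repr\'esentations $p$-adiques et $B$-paires}, Algebra Number Theory 2 (2008).

\bibitem[BK90]{BK} S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[BD20]{BD1} C. Breuil and Y. Ding, \emph{Higher $\mathcal{L}$-invariants for $\GL_3(\Q_p)$ and local-global compatibility}, Camb. J. Math. 8 (2020).

\bibitem[BD21]{BD2} C. Breuil and Y. Ding, \emph{Bernstein eigenvarieties}, arXiv:2109.06696.

\bibitem[BHS17]{BHS1} C. Breuil, E. Hellmann and B. Schraen, \emph{Une interpr\'etation modulaire de la vari\'et\'e trianguline}, Math. Ann. 367 (2017).

\bibitem[BHS19]{BHS2} C. Breuil, E. Hellmann and B. Schraen, \emph{A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).

\bibitem[Car12]{Ca1} A. Caraiani, \emph{Local-global compatibility and the action of monodromy on nearby cycles}, Duke Math. J. 161 (2012).

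\bibitem[Car14]{Ca2} A. Caraiani, \emph{Monodromy and local-global compatibility for $l = p$}, Algebra Number Theory 8 (2014).

\bibitem[Che04]{Ch1} G. Chenevier, \emph{Familles $p$-adiques de formes automorphes pour $\GL_n$}, J. Reine Angew. Math. 570 (2004).

\bibitem[Che11]{Ch2} G. Chenevier, \emph{On the infinite fern of Galois representations of unitary type}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem[Che14]{Ch3} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, Automorphic forms and Galois representations 1, Cambridge Univ. Press, 2014.

\bibitem[Din]{Di} Y. Ding, \emph{$\GL_2(\Q_p)$-ordinary families and automorphy lifting}, preprint, 2019.

\bibitem[Eme06a]{Em1} M. Emerton, \emph{On the interpolation of systems of eigenvalues attached to automorphic Hecke eigenforms}, Invent. Math. 164 (2006).

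\bibitem[Eme06b]{Em2} M. Emerton, \emph{Jacquet modules of locally analytic representations of $p$-adic reductive groups I}, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006).

\bibitem[EP20]{EP} M. Emerton and V. Pa\v{s}k\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7 (2020).

\bibitem[Ger19]{Ge} D. Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations}, Math. Ann. 373 (2019).

\bibitem[GM98]{GM} F. Gouv\^ea and B. Mazur, \emph{On the density of modular representations}, Computational perspectives on number theory, Amer. Math. Soc., 1998.

\bibitem[HMS22]{HMS} E. Hellmann, C. Margerin and B. Schraen, \emph{Density of automorphic points in deformation rings of polarized global Galois representations}, Duke Math. J. 171 (2022).

\bibitem[HS22]{HS} V. Hernandez and B. Schraen, \emph{The infinite fern in higher dimensions}, arXiv:2210.10564.

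\bibitem[dJ95]{dJ} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES 82 (1995).

\bibitem[Kat93]{Ka} K. Kato, \emph{Lectures on the approach to Iwasawa theory for Hasse--Weil $L$-functions via $B_{\dR}$}, Lecture Notes in Math. 1553, Springer, 1993.

\bibitem[KPX14]{KPX} K. Kedlaya, J. Pottharst and L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).

\bibitem[Kis03]{Ki} M. Kisin, \emph{Overconvergent modular forms and the Fontaine--Mazur conjecture}, Invent. Math. 153 (2003).

\bibitem[Lab11]{La} J.-P. Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, On the stabilization of the trace formula, Int. Press, 2011.

\bibitem[Loe11]{Lo1} D. Loeffler, \emph{Overconvergent algebraic automorphic forms}, Proc. Lond. Math. Soc. 102 (2011); arXiv:0901.2279.

\bibitem[Loe20]{Lo2} D. Loeffler, \emph{$P$-adic $L$-functions in universal deformation families}, arXiv:2003.13738.

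\bibitem[NT21]{NT1} J. Newton and J. A. Thorne, \emph{Symmetric power functoriality for holomorphic modular forms}, Publ. Math. IH\'ES 134 (2021).

\bibitem[NT23]{NT2} J. Newton and J. A. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Tho22]{Th} J. A. Thorne, \emph{On the vanishing of adjoint Bloch--Kato Selmer groups of irreducible automorphic Galois representations}, arXiv:2207.04925.

\end{thebibliography}

\end{document}
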